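\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Part}{Part}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\range}{range}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathord{\upharpoonright}}

\title[Coherent extension with functions]{Coherent extension of partial automorphisms, functions of higher arity and free amalgamation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Herwig--Lascar and Hodkinson--Otto extension theorems, in coherent form, for finite structures with relations and partial or set-valued functions of any arity. The general theorems known before required all functions to be unary. In particular, every free amalgamation class has the coherent extension property for partial automorphisms. This answers questions on partial binary functions and partial Steiner systems. We obtain the same property for Steiner triple and quadruple systems, for finite algebras, and for graphs of large girth with their natural closure. The extensions we construct are locally trees of copies of the given structure. We deduce that the automorphism groups of free homogeneous structures with functions have dense locally finite subgroups and ample generics.
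\end{abstract}

\maketitle

\section{Introduction}

Our aim is to extend the theorems of Herwig and Lascar \cite[Theorem 3.2]{HL} and of Hodkinson and Otto \cite[Theorem 9]{HO} to structures with functions of any arity. We do this for the coherent forms of these theorems, which Siniora and Solecki \cite{SS} proved for relational structures. The most general results so far, due to Hubi\v{c}ka, Kone\v{c}n\'y and Ne\v{s}et\v{r}il \cite{HKN}, allow unary functions. The case of one partial binary function was posed as an open problem even without coherence \cite{HK}. Our result for classes of structures is Theorem~\ref{T:classes}. It follows from Theorem~\ref{T:main}, which describes a single finite extension in more detail.

Throughout, $\mathcal L$ is a language of any cardinality, with relation and function symbols of arbitrary finite arities. As in \cite{EHN,HKN}, an $r$-ary function symbol $f$ is interpreted in a structure $A$ as a map $f^A\colon A^r\to\mathcal P(A)$. \emph{Partial} functions are those whose values have at most one element, and \emph{total} functions are those whose values have exactly one. A \emph{substructure} is a subset $D$, possibly empty, such that $f^A(\bar a)\subseteq D$ for all $f$ and all $\bar a\in D^r$, with the induced relations and functions. A \emph{homomorphism} $h$ preserves relations and satisfies $h(f(\bar a))\subseteq f(h(\bar a))$. An \emph{embedding} is an isomorphism onto a substructure. We write $\Part(A)$ for the set of isomorphisms between substructures of $A$. An \emph{inverse submonoid} of $\Part(A)$ is a subset that contains $\id_A$ and is closed under inverses and composition of partial maps.

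\begin{definition}
A map $\phi$ from an inverse submonoid of $\Part(A)$ to a group is \emph{coherent} if $\phi(p_1\circ p_2)=\phi(p_1)\phi(p_2)$ whenever $\range(p_2)=\dom(p_1)$.

A structure $B$ having $A$ as a substructure is an \emph{EPPA-extension} of $A$ if each $p\in\Part(A)$ extends to some $\phi(p)\in\Aut(B)$. The extension is \emph{coherent} if $\phi$ can be chosen coherent. A class of finite structures has \emph{(coherent) EPPA} if every member has a (coherent) EPPA-extension in the class.
\end{definition}

Call a tuple \emph{active} if it belongs to a relation or if some function has a non-empty value at it.

\begin{definition}
A structure $B$ is the \emph{free amalgam} of its substructures $B_1,B_2$ if $B=B_1\cup B_2$ and every active tuple lies in $B_1$ or in $B_2$. A structure is \emph{irreducible} if it is not a free amalgam of two proper substructures. A \emph{free amalgamation class} is a class of finite structures closed under isomorphisms, substructures and free amalgams.

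A \emph{homomorphism-embedding} is a homomorphism that restricts to an embedding on every irreducible substructure. For a family $\mathcal F$ of finite structures, $B$ is \emph{$\mathcal F$-free} if no member of $\mathcal F$ has a homomorphism to $B$.
\end{definition}

\begin{theorem}\label{T:classes}
Let $A$ be a finite $\mathcal L$-structure and $\mathcal F$ a family of finite $\mathcal L$-structures.
\begin{enumerate}[label=(\roman*),noitemsep]
\item If the members of $\mathcal F$ have bounded size and $A$ has an $\mathcal F$-free EPPA-extension, possibly infinite, then $A$ has a finite $\mathcal F$-free coherent EPPA-extension.
\item The same conclusion holds for arbitrary $\mathcal F$ if $A$ has a finite $\mathcal F$-free EPPA-extension.
\item Every free amalgamation class of $\mathcal L$-structures has coherent EPPA.
\end{enumerate}
Parts (i) and (ii) remain true if $\mathcal F$-freeness is defined using homomorphism-embeddings.
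\end{theorem}

For finite relational languages, (i) and (iii) are \cite[Theorem 1.10 and Corollary 4.6]{SS}. Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{EHN} proved EPPA for free amalgamation classes with unary functions. Both (i) and (iii) are proved for unary functions in \cite{HKN}, where certain special functions of higher arity are also treated. Part (ii) shows that EPPA implies coherent EPPA for every class defined by forbidden homomorphisms. Examples announced in \cite[Section 5]{BHK} show that this implication fails for general classes.

The bound on size in (i) cannot be dropped. Let $\mathcal F$ consist of all directed cycles and let $A$ be one directed edge. Then $(\mathbb Q,<)$ is an $\mathcal F$-free EPPA-extension of $A$, but every finite EPPA-extension contains a directed cycle.

We next list some applications. The terms used in them are defined in Sections~\ref{S:examples} and~\ref{S:groups}.

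\begin{corollary}\label{C:examples}
The following classes have coherent EPPA:
\begin{enumerate}[label=(\alph*),noitemsep]
\item all finite $\mathcal L$-structures with partial functions, and all finite $\mathcal L$-structures with total functions;
\item finite partial Steiner $(t,k)$-systems, with respect to closed subsystems;
\item finite Steiner triple systems, and finite Steiner quadruple systems;
\item finite graphs with no cycle of length at most $g$, with respect to closed subgraphs.
\end{enumerate}
\end{corollary}

EPPA for a partial binary function is asked for in \cite{HK}, for partial Steiner triple systems in \cite{EHN,BCHK,HK}, and for Steiner triple systems in \cite{EHN}.

\begin{corollary}\label{C:groups}
Suppose that $\mathcal L$ has no nullary function symbols. Let $\mathcal C$ be a free amalgamation class with countably many isomorphism types, or the class of finite Steiner triple or quadruple systems, or the class of all finite algebras in a finite language $\mathcal L$. Then the automorphism group of the Fra\"{\i}ss\'e limit of $\mathcal C$ has a dense locally finite subgroup, ample generics and the small index property.
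\end{corollary}

We need one more notion to state the theorem behind these results.

\begin{definition}\label{D:tree}
Let $A$ be a substructure of $B$ and let $\Gamma\leq\Aut(B)$. The sets $\gamma A$, for $\gamma\in\Gamma$, are called \emph{translates}. A substructure $T$ of $B$ is a \emph{tree of translates} if $T=A_0\cup\dots\cup A_r$ for translates $A_i$ such that
\begin{enumerate}[label=(T\arabic*),noitemsep]
\item for each $i\geq1$ there is $j<i$ with $A_i\cap(A_0\cup\dots\cup A_{i-1})\subseteq A_j$;
\item every translate meets $T$ in a subset of some $A_i$.
\end{enumerate}
\end{definition}

Suppose that every active tuple of $B$ lies in a translate, and put $T_i=A_0\cup\dots\cup A_i$. By (T2) and repeated use of (T1), every active tuple from $T_i$ lies in one of $A_0,\dots,A_i$. Hence $T_i$ is a substructure, and it is the free amalgam of $T_{i-1}$ and $A_i$.

\begin{theorem}\label{T:main}
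Let $A$ be a finite $\mathcal L$-structure, $P$ an inverse submonoid of $\Part(A)$, and $n\geq1$. There are a finite structure $B$ having $A$ as a substructure, a group $\Gamma\leq\Aut(B)$ and a coherent map $\phi\colon P\to\Gamma$, with $p\subseteq\phi(p)$ for all $p\in P$, such that
\begin{enumerate}[label=(\roman*),noitemsep]
\item every point and every active tuple of $B$ lies in a translate, and for each $\gamma\in\Gamma$ the restriction of $\gamma$ to $A\cap\gamma^{-1}A$ belongs to $P$;
\item every set of at most $n$ points of $B$ is contained in a tree of translates;
\item every irreducible substructure of $B$ is contained in a translate.
\end{enumerate}
Suppose also that $A$ is a substructure of a given finite structure $M$, and that each $p\in P$ extends to an automorphism of $M$. Then we can further require that
\begin{enumerate}[label=(\roman*),noitemsep,start=4]
\item there is a homomorphism-embedding $B\to M$ that is the identity on $A$.
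\end{enumerate}
\end{theorem}

For unary functions, \cite[Theorem 1.2]{HKN} provides homomorphism-embeddings from the small substructures of $B$ into tree amalgams of copies of $A$, and it gives coherence in (iv) when $M$ is itself coherent. In (ii) above, the tree is a substructure of $B$. This is what makes Corollary~\ref{C:examples}(d) possible.

We now derive Theorem~\ref{T:classes}. In each part we take $P=\Part(A)$.

\begin{proof}[Proof of Theorem~\ref{T:classes}(i) and (ii)]
Part (ii) is immediate from Theorem~\ref{T:main}(iv). For (i), let $n$ bound the sizes of the members of $\mathcal F$, let $M$ be the given extension, and take $B$ from Theorem~\ref{T:main}. The image of any map from a member of $\mathcal F$ to $B$ lies in a tree of translates $T=\gamma_0A\cup\dots\cup\gamma_rA$. It therefore suffices to find a homomorphism-embedding $T\to M$.

Put $\sigma_0=\id_M$. For $i\geq1$, take $j<i$ as in (T1). The restriction of $\gamma_j^{-1}\gamma_i$ to $A\cap\gamma_i^{-1}\gamma_jA$ lies in $P$, so it extends to some $\tau\in\Aut(M)$. Put $\sigma_i=\sigma_j\tau$. The embeddings $\sigma_i\gamma_i^{-1}\colon\gamma_iA\to M$ and $\sigma_j\gamma_j^{-1}\colon\gamma_jA\to M$ agree on the intersection of their domains. By (T1), the maps $\sigma_i\gamma_i^{-1}$ together define a map $T\to M$. Every active tuple and every irreducible substructure of $T$ lies in some $\gamma_iA$, so this map is a homomorphism-embedding.
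\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:classes}(iii)]
Let $A$ belong to a free amalgamation class $\mathcal C$, and take $B$ from Theorem~\ref{T:main}. A substructure of $B$ is either irreducible, and then embeds in $A$, or is a free amalgam of two smaller substructures. By induction on size, every substructure of $B$, including $B$, belongs to $\mathcal C$.
\end{proof}

The combinatorial work closest to Theorem~\ref{T:main} is that of Otto. Using finite groupoids without short coset cycles, he constructed locally acyclic relational structures whose pieces overlap in a prescribed way \cite{O17,O18}; see also \cite[Theorem 4.19]{ABO2}. Apart from coherence, parts (i) and (ii) are close in content to these results. Moreover, (i) implies that $\{(p,\gamma)\in P\times\Gamma : p\subseteq\gamma\}$ is a finite $F$-inverse cover of $P$. Such covers were shown to exist, in a stronger form that preserves generators, by Auinger, Bitterlich and Otto \cite{ABO1}. Plain EPPA for partial functions and partial Steiner systems can also be deduced from their theorem, although we have not seen this recorded. Our main additions are coherence, parts (iii) and (iv), and a short proof that uses no groupoids.

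The difficulty with functions is that two translates of $A$ may meet in a set that is not a substructure. We first embed $A$ in a finite set $X$ in which each domain $D$ of a map from $P$ is cut out by a set $U_D$ that meets every translate of $A$ in a substructure. We then unfold $X$ along a finite group generated by involutions. The sets $U_D$ allow each generator to perform a legitimate gluing at \emph{every} copy of $A$. As a result, the points of $B$ correspond to cosets of subgroups generated by sets of generators, and Otto's simpler theorem on groups \cite{O12} suffices.

In Section~\ref{S:construction} we construct $B$ and prove Theorem~\ref{T:main}(i). Part (ii) is proved in Section~\ref{S:trees}, and parts (iii) and (iv) in Section~\ref{S:irreducible}. Sections~\ref{S:examples} and~\ref{S:groups} contain the proofs of Corollaries~\ref{C:examples} and~\ref{C:groups}.

\section{Construction of the Coherent Extension}\label{S:construction}

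\emph{In Sections~\ref{S:construction}--\ref{S:irreducible}, $A$ and $P$ are as in Theorem~\ref{T:main}, and $A$ is non-empty.} (If $A$ is empty, take $B=A$.)

Let $\mathcal D$ be the set of domains of elements of $P$. It contains $A$ and is closed under intersections, and $\id_D\in P$ for $D\in\mathcal D$. Each $p\in P$ maps the members of $\mathcal D$ inside its domain onto those inside its range. We write $p\colon D\to D'$ when $\dom(p)=D$ and $\range(p)=D'$.

Fix a finite set $M\supseteq A$ and a group $\Sigma\leq\Sym(M)$ such that each $p\in P$ extends to an element of $\Sigma$. For part (iv) we use the given $M$ and $\Sigma=\Aut(M)$. Otherwise we take $M=A$ and $\Sigma=\Sym(A)$.

\subsection{Two lemmas behind the construction}

The first lemma uses counting in the manner of Hrushovski \cite{Hr} and Herwig and Lascar \cite{HL}. The order-preserving choice that gives coherence comes from \cite[Lemma 2.1]{SS}.

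\begin{lemma}\label{L:count}
There are a finite set $X\supseteq A$, a finite group $Q$ acting on $X$, a coherent map $\psi\colon P\to Q$ with $\psi(p)$ extending $p$, sets $U_D\subseteq X$ for $D\in\mathcal D$, and a map $\theta\colon X\to M$, such that
\begin{enumerate}[label=(\alph*),noitemsep]
\item $U_D\cap A=D$, and $qU_D\cap A\in\mathcal D$ for all $q\in Q$;
\item $\theta\res A=\id_A$, and for each $q\in Q$ the map $(\theta\circ q)\res A$ extends to an element of $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=2^{|A|}$. Define integers $\mu(D)$, for $D\in\mathcal D$, by the equations
\[
\sum_{C\in\mathcal D,\ C\supseteq D}\mu(C)=c^{|A|-|D|}.
\]
Downward induction gives $1\leq\mu(D)\leq c^{|A|-|D|}$. Indeed, fewer than $c$ sets $C$ properly contain $D$, and each contributes between $1$ and $c^{|A|-|D|-1}$.

Let $(C_j)_{j\in J_1}$ list each $C\in\mathcal D$ exactly $\mu(C)$ times, and let $u_j\colon A\to\{0,1\}$ be the indicator function of $C_j$. Let $J_2=\Sigma$, and put $u_\sigma=\sigma\res A$ for $\sigma\in J_2$. We claim that for $i=1,2$, for $p\colon D\to D'$ in $P$, and for every function $t$ on $D'$, the sets
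\begin{equation}\label{E:cells}
\{j\in J_i : u_j\res D=t\circ p\}\quad\text{and}\quad\{j\in J_i : u_j\res D'=t\}
\end{equation}
have the same size. For $i=2$, multiply on the right by an extension of $p$ in $\Sigma$. For $i=1$, let $\overline Y$ denote the least member of $\mathcal D$ containing a set $Y\subseteq A$. Exactly $c^{|A|-|\overline Y|}$ indices $j$ satisfy $Y\subseteq C_j$. If $Y\subseteq D$, then $\overline{pY}=p\overline Y$, so this number is the same for $Y$ and $pY$. The claim follows by inclusion--exclusion.

Order $J_1$ and $J_2$ linearly, and let $Q=\Sym(J_1)\times\Sym(J_2)$. Let $\psi(p)$ map the first set in \eqref{E:cells} increasingly onto the second, for all $i$ and $t$. A composition of increasing bijections is increasing, so $\psi$ is coherent.

Let $Q$ act on $X=\{0,1\}^{J_1}\times M^{J_2}$ by $(qx)_{qj}=x_j$. Identify $a\in A$ with $(u_j(a))_j\in X$; this is injective because of the coordinate $\id_M\in J_2$. For $a\in\dom(p)$ we have $u_{\psi(p)j}(pa)=u_j(a)$ for all $j$, that is, $\psi(p)a=pa$.

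For $D\in\mathcal D$, choose $j\in J_1$ with $C_j=D$ and put $U_D=\{x : x_j=1\}$. Then $qU_D\cap A=C_{qj}$, which gives (a). Let $\theta(x)$ be the coordinate of $x$ at $\id_M\in J_2$. Then $\theta(qa)=\sigma(a)$ for all $a\in A$, where $\sigma=q^{-1}(\id_M)\in J_2$. This gives (b).
\end{proof}

For a finite set $E$, let $W$ be the group generated by $E$ subject to the relations $e^2=1$. For a quotient $G$ of $W$ and $\alpha\subseteq E$, let $G[\alpha]$ be the subgroup generated by the image of $\alpha$. All cosets below are left cosets. The next lemma and its method of proof are due to Otto \cite{O12,O18}. We include a proof of the form we need.

\begin{lemma}\label{L:otto}
Let $W$ act on a finite set $V$, and let $N\geq3$. There is a finite quotient $G$ of $W$ such that
\begin{enumerate}[label=(\alph*),noitemsep]
\item the action on $V$ factors through $G$, and every permutation of $E$ induces an automorphism of $G$;
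\item $G[\alpha]\cap G[\beta]=G[\alpha\cap\beta]$ for all $\alpha,\beta\subseteq E$;
\item if $3\leq m\leq N$, $g_i\in G[\alpha_i]$ and $g_1\cdots g_m=1$, then there is $i$ with $1<i<m$ and $g_i\in G[\alpha_{i-1}\cap\alpha_i]\,G[\alpha_i\cap\alpha_{i+1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $H$ be a finite quotient of $W$. A \emph{chain over $H$} is specified by sets $\alpha_1,\dots,\alpha_m\subseteq E$, where $1\leq m\leq N$, and elements $g_i\in H[\alpha_i]$ with
\begin{equation}\label{E:chain}
g_i\notin H[\alpha_{i-1}\cap\alpha_i]\,H[\alpha_i\cap\alpha_{i+1}]\qquad(1<i<m).
\end{equation}
Its \emph{width} is $\max_i|\alpha_i|$. Take disjoint copies $Z_i$ of the groups $H[\alpha_i]$. For $i<m$ and $h\in H[\alpha_i\cap\alpha_{i+1}]$, identify $g_ih\in Z_i$ with $h\in Z_{i+1}$. Condition \eqref{E:chain} says exactly that the two subsets of $Z_i$ used in these identifications are disjoint. So in the resulting set $Z$ we have $Z_i\cap Z_j=\emptyset$ for $|i-j|\geq2$. Let $e\in E$ act by right multiplication on each $Z_i$ with $e\in\alpha_i$, and let it fix all other points of $Z$. The rules agree on overlaps, so they define a right action of $W$ on $Z$.

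Let $G_0$ be the quotient of $W$ by the intersection of all $\Sym(E)$-images of the kernel of the action on $V$. For $k\geq1$, let $G_k$ be the quotient of $W$ by those elements that are trivial in $G_{k-1}$ and act trivially on all chains over $G_{k-1}$ of width at most $k$. Each $G_k$ is finite. It satisfies (a), since its definition is invariant under permutations of $E$. We prove the following by induction on $k\geq1$; then $G=G_{|E|}$ is as required.
\begin{itemize}[noitemsep,leftmargin=3em]
\item[$(\mathrm I_k)$] The map $G_k\to G_{k-1}$ is injective on $G_k[\beta]$ whenever $|\beta|\leq k$.
\item[$(\mathrm{II}_k)$] Statements (b) and (c) hold in $G_k$ for sets of size at most $k$.
\end{itemize}
Note that $(\mathrm{II}_0)$ holds trivially. Write $H=G_{k-1}$.

\emph{Proof of $(\mathrm I_k)$.} Let $Z$ be a chain over $H$ of width at most $k$, let $|\beta|\leq k$, and let $O$ be an orbit of $W[\beta]$ on $Z$. We must show that $W[\beta]$ acts on $O$ through $H[\beta]$. If $O$ meets some $Z_i$ with $\beta\subseteq\alpha_i$, then $O$ is a coset of $H[\beta]$ in $Z_i$, and we are done.

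Otherwise $\beta_i=\beta\cap\alpha_i$ has size at most $k-1$ whenever $O$ meets $Z_i$. For such $i$ with $i<m$ we have
\[
H[\beta_i]\cap H[\alpha_i\cap\alpha_{i+1}]=H[\beta_i\cap\beta_{i+1}].
\]
This is trivial if $\alpha_i=\alpha_{i+1}$, and it follows from $(\mathrm{II}_{k-1})$ otherwise. Thus, if a coset of $H[\beta_i]$ in $O\cap Z_i$ meets $Z_{i+1}$, it does so in a single coset of $H[\beta_i\cap\beta_{i+1}]$. In particular it meets only one coset of $H[\beta_{i+1}]$ in $Z_{i+1}$. The same holds with $i-1$ in place of $i+1$.

It follows that $O$ meets $Z_i$ exactly for the $i$ in some interval, and meets each such $Z_i$ in one coset of $H[\beta_i]$. Consecutive cosets are glued along a coset of $H[\beta_i\cap\beta_{i+1}]$, and the two gluing sets in each are disjoint. So, as a $W[\beta]$-set, $O$ is a chain over $H$ of width at most $k-1$. If $k=1$, it is a single point. If $k\geq2$, then by $(\mathrm I_{k-1})$ it is also a chain over $G_{k-2}$, and $H$ acts on such chains by definition.

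\emph{Proof of $(\mathrm{II}_k)$.} Suppose that $|\alpha_i|\leq k$, $g_i\in G_k[\alpha_i]$ and $g_1\cdots g_m=1$, where $2\leq m\leq N$. By $(\mathrm I_k)$ we may identify $G_k[\alpha_i]$ with $H[\alpha_i]$. Assume \eqref{E:chain}, and form the chain, on which $G_k$ acts. The element $g_i$ moves $1\in Z_i$ to $g_i\in Z_i$, which for $i<m$ is $1\in Z_{i+1}$. Since the product is trivial, the point $1\in Z_1$ belongs to $Z_m$. This is impossible for $m\geq3$, which proves (c). For $m=2$ condition \eqref{E:chain} is vacuous, and we obtain $g_1\in H[\alpha_1\cap\alpha_2]$. This proves (b).
\end{proof}

\subsection{Extending isomorphisms with controlled overlaps}

Fix the objects given by Lemma~\ref{L:count}. They do not depend on $n$, so we may assume that $n\geq|X|$. Put
\[
w=|A|,\qquad N=2nw5^w+2,\qquad E=Q\times\mathcal D .
\]
Define a relation on $E$ by
\[
(q,D')\sim(q\psi(p),D)\qquad\text{for $q\in Q$ and $p\colon D\to D'$ in $P$.}
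\]
Since $\psi$ is coherent, this is an equivalence relation. Write $[q,D]$ for the class of $(q,D)$. Let $V$ be the disjoint union of $Q$ and $E/{\sim}$, and let $v_0\in V$ be the identity element of $Q$. Let $e=(q,D)\in E$ act on $V$ as the transposition of $q$ and $[q,D]$.

For $q\in Q$, $e=(q,D)\in E$ and $x\in X$, put
\[
X_q=qA,\qquad X_{[q,D]}=qD,\qquad U_e=qU_D,\qquad \alpha_x=\{e\in E : x\in U_e\}.
\]
The set $X_{[q,D]}$ is well defined because $\psi(p)$ extends $p$. By Lemma~\ref{L:count}(a), we have $U_e\cap qA=qD$. Hence
\begin{equation}\label{E:invariant}
\text{if $e\in\alpha_x$ and $v\in V$, then}\quad x\in X_v\iff x\in X_{ev}.
\end{equation}

Let $G$ be given by Lemma~\ref{L:otto} for $E$, $V$ and $N$, acting on $V$ on the left. The group $Q$ acts on $E$ and $V$ by left multiplication, and hence on $G$ by automorphisms $h\mapsto{}^qh$. Conjugating the transposition $e$ by $q$ gives the transposition $qe$, so $G\rtimes Q$ acts on $V$. Since $\alpha_{qx}=q\alpha_x$, it also acts on
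\[
\widetilde X=\{(x,hG[\alpha_x]) : x\in X,\ h\in G\}
\]
by $gq\cdot(x,hG[\alpha_x])=(qx,\;g\,{}^qh\,G[\alpha_{qx}])$. A semidirect product of this kind is also used in \cite{ABO1}. We identify $a\in A$ with $(a,G[\alpha_a])\in\widetilde X$.

Let $\Gamma$ be the stabiliser of $v_0$ in $G\rtimes Q$. Thus $hq\in\Gamma$ if and only if $h^{-1}v_0=q$. Define
\[
B(h)=\{(x,hG[\alpha_x]) : x\in X_{h^{-1}v_0}\}\quad(h\in G),\qquad B=\bigcup_{h\in G}B(h).
\]

\begin{lemma}\label{L:cosets}
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $\gamma=hq\in\Gamma$, then $\gamma A=B(h)$. Every set $B(h)$ is contained in a translate. In particular, $B=\Gamma A$.
\item A point $(x,K)\in B$ belongs to $B(h)$ if and only if $h\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first assertion follows from the definitions. It shows that $B(h)$ is a translate when $h^{-1}v_0\in Q$. Suppose that $h^{-1}v_0=[q,D]$, and put $e=(q,D)$. Then $(he)^{-1}v_0=q$, so $B(he)$ is a translate. For $x\in qD$ we have $e\in\alpha_x$, and so $hG[\alpha_x]=heG[\alpha_x]$. Hence $B(h)\subseteq B(he)$.

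(b) Necessity is clear. Conversely, choose $h_0$ with $(x,K)\in B(h_0)$. Any $h\in K$ has the form $h_0g$ with $g\in G[\alpha_x]$, and then $h^{-1}v_0=g^{-1}h_0^{-1}v_0$. By \eqref{E:invariant}, $x\in X_{h^{-1}v_0}$.
\end{proof}

For $D\in\mathcal D$ put $e_D=(1,D)\in E$. For $p\colon D\to D'$ in $P$ define
\[
\phi(p)=e_{D'}\,\psi(p)\,e_D\in G\rtimes Q .
\]

\begin{lemma}
The map $\phi$ is coherent and takes values in $\Gamma$, and $\phi(p)$ extends $p$.
\end{lemma}

\begin{proof}
Coherence follows from that of $\psi$ and from $e_D^2=1$. Applying the three factors of $\phi(p)$ to $v_0$ in turn gives $[1,D]$, then $[\psi(p),D]=[1,D']$, and then $v_0$. So $\phi(p)\in\Gamma$. If $a\in D$, then $e_D\in\alpha_a$, so $e_D$ fixes $(a,G[\alpha_a])$. The element $\psi(p)$ sends this point to $(pa,G[\alpha_{pa}])$, which is fixed by $e_{D'}$.
\end{proof}

\begin{lemma}\label{L:overlap}
For each $\gamma\in\Gamma$, the restriction of $\gamma$ to $A\cap\gamma^{-1}A$ belongs to $P$.
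\end{lemma}

\begin{proof}
Write $\gamma=hq$. By Lemma~\ref{L:otto}(b), there is a least $\alpha\subseteq E$ with $h\in G[\alpha]$. By Lemma~\ref{L:cosets}, a point $a\in A$ lies in $\gamma A$ if and only if $h\in G[\alpha_a]$, that is, if and only if $\alpha\subseteq\alpha_a$. So $A\cap\gamma A$ is identified with the subset
\[
C=A\cap\bigcap_{e\in\alpha}U_e
\]
of $X$. By Lemma~\ref{L:count}(a), $C\in\mathcal D$. On $C$ the map $\gamma^{-1}$ agrees with $q^{-1}$. It remains to show that $q^{-1}\res C\in P$, since the map in the statement is its inverse.

Write $h^{-1}$ as a word in $\alpha$ and apply its letters to $v_0$ one at a time, ignoring the steps that do not move the current point. We obtain a walk from $v_0$ to $q$ that alternates between $Q$ and $E/{\sim}$. By \eqref{E:invariant}, $C\subseteq X_v$ for every $v$ on the walk. Two consecutive steps starting in $Q$ have the form
\[
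q',\qquad [q',D']=[q'',D],\qquad q'',
\]
where $q''=q'\psi(p)$ for some $p\colon D\to D'$ in $P$. Since $C\subseteq q'D'$, we get
\[
(q'')^{-1}\res C=p^{-1}\circ\big((q')^{-1}\res C\big).
\]
Starting from $\id_C\in P$, induction along the walk gives $q^{-1}\res C\in P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(i)]
Make $B$ into a structure by putting
\[
R^B=\bigcup_{\gamma\in\Gamma}\gamma R^A,\qquad
f^B(\bar b)=\bigcup\{\gamma f^A(\gamma^{-1}\bar b) : \gamma\in\Gamma,\ \bar b\text{ lies in }\gamma A\}.
\]
Then $\Gamma$ acts by automorphisms, and every active tuple lies in a translate. Suppose that $\bar b$ lies in both $A$ and $\gamma A$. By Lemma~\ref{L:overlap}, $\gamma$ restricts to an isomorphism between substructures of $A$ that takes $\gamma^{-1}\bar b$ to $\bar b$. Hence $\bar b\in\gamma R^A$ if and only if $\bar b\in R^A$, and $\gamma f^A(\gamma^{-1}\bar b)=f^A(\bar b)$. So $A$ is a substructure of $B$. Passing from $\Gamma$ and $\phi$ to their images in $\Aut(B)$, we obtain (i).
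\end{proof}

It follows from the definition of $f^B$ that
\begin{equation}\label{E:sub}
\text{$Y\subseteq B$ is a substructure if $Y\cap\gamma A$ is a substructure for all $\gamma\in\Gamma$.}
\end{equation}

\section{Trees of Translates and the Herwig--Lascar Theorem}\label{S:trees}

Make $B$ into a graph by joining two distinct points when they lie in a common translate. By Lemma~\ref{L:cosets}, distinct points $(x,K)$ and $(x',K')$ are adjacent if and only if $K\cap K'\neq\emptyset$.

\begin{lemma}\label{L:chordal}
The graph on $B$ has no chordless cycle of length $m$ with $4\leq m\leq N$. Every clique lies in a translate, and so has at most $w$ points.
\end{lemma}

\begin{proof}
Let $3\leq m\leq N$. Let $K_i$ be a coset of $G[\alpha_i]$ and let $h_i\in K_i\cap K_{i+1}$, for $1\leq i\leq m$, with indices modulo $m$. The elements $g_i=h_{i-1}^{-1}h_i\in G[\alpha_i]$ have product $1$. By Lemma~\ref{L:otto}(c), for some $i$ we have $g_i=uu'$ with $u\in G[\alpha_{i-1}\cap\alpha_i]$ and $u'\in G[\alpha_i\cap\alpha_{i+1}]$. Then
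\[
h_{i-1}u=h_i(u')^{-1}\in K_{i-1}\cap K_i\cap K_{i+1}.
\]
For $m\geq4$ this gives a chord in any cycle of length $m$.

For $m=3$ it shows that three pairwise intersecting cosets of subgroups $G[\alpha]$ have a common element. The same then holds for any number of such cosets. Indeed, the intersection of two of them is again such a coset, by Lemma~\ref{L:otto}(b), and it meets all the others, so we can use induction. If $h$ lies in the cosets of all points of a clique, then the clique lies in $B(h)$, and hence in a translate.
\end{proof}

We use a standard fact \cite{Ga}. A finite \emph{chordal} graph, that is, one with no chordless cycle of length at least $4$, is the intersection graph of a family of subtrees of a finite tree. Moreover, its maximal cliques can be listed as $Y_0,\dots,Y_r$ so that, for each $i\geq1$, the set $Y_i\cap(Y_0\cup\dots\cup Y_{i-1})$ lies in some $Y_j$ with $j<i$.

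Call a set of vertices of a graph \emph{convex} if it contains every chordless path of length at most $3$ whose ends belong to it. Bounds on convex hulls of the following kind also come from \cite{O12}.

\begin{lemma}\label{L:hull}
Let a finite graph have no clique with more than $w$ vertices and no chordless cycle of length between $4$ and $N$. Then every non-empty set $S$ of at most $n$ vertices lies in a convex set with at most $N-2$ vertices.
\end{lemma}

\begin{proof}
Suppose first that the graph is chordal. Represent it by subtrees $\tau_x$ of a tree $\tau$. For a node $s$ put $I_s=\{x : s\in\tau_x\}$. This is a clique, so $|I_s|\leq w$. Mark one node of $\tau_x$ for each $x\in S$, and also mark the branch nodes of the subtree that these span. At most $2n$ nodes are marked. Call two marked nodes \emph{consecutive} if no marked node lies strictly between them. The number of consecutive pairs is one less than the number of marked nodes. Each component of the set of unmarked nodes has at most two marked neighbours, and if it has two, they are consecutive.

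Give a consecutive pair $s,t$ the weight $5^{w-|I_s\cap I_t|}$. Suppose that the path from $s$ to $t$ can be cut into at most four segments such that the ends $u,u'$ of each segment satisfy $|I_u\cap I_{u'}|>|I_s\cap I_t|$. Then mark the cutting nodes. This keeps the properties above and lowers the total weight. Repeat as long as possible. The total weight was initially at most $(2n-1)5^w$, and each pair has weight at least $1$. So we stop with at most $2n5^w$ marked nodes. Let $U$ be the union of the sets $I_s$ over marked $s$. Then $S\subseteq U$ and $|U|\leq N-2$.

If $U$ is not convex, there is a chordless path $x_0,\dots,x_r$, with $r\in\{2,3\}$, of which only the ends lie in $U$. The subtrees of its inner vertices lie in one component of the set of unmarked nodes. So $\tau_{x_0}$ and $\tau_{x_r}$ contain marked neighbours $s$ and $t$, respectively, of this component. Since $x_0$ and $x_r$ are not adjacent, we have $s\neq t$, and no $x_i$ lies in $I_s\cap I_t$. The subtrees $\tau_{x_i}$ cover all edges of the path from $s$ to $t$. So this path can be cut into at most four segments, each inside one $\tau_{x_i}$. For the ends $u,u'$ of such a segment, $I_u\cap I_{u'}$ contains $(I_s\cap I_t)\cup\{x_i\}$. This contradicts the fact that the process has stopped.

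In the general case, start with $S$. As long as the current set is not convex, add the vertices of a path that witnesses this. Each step adds at most two vertices. Suppose that the size exceeds $N-2$ at some point, and let $U'$ be the first set for which it does. Then $|U'|\leq N$, so $U'$ induces a chordal graph. By construction, $U'$ is the only convex subset of this graph that contains $S$. This contradicts the first case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(ii)]
By Lemmas~\ref{L:chordal} and~\ref{L:hull}, the given points lie in a non-empty convex set $U\subseteq B$ with $|U|\leq N$. This set induces a chordal graph. List its maximal cliques $Y_0,\dots,Y_r$ as above, and choose translates $A_i\supseteq Y_i$. By maximality, $A_i\cap U=Y_i$. Put $T=A_0\cup\dots\cup A_r$.

We claim that a point $b\in A_i\setminus U$ lies in no $A_j$ with $j\neq i$, and that all its neighbours in $T$ lie in $A_i$. If not, there is $b'$, equal or adjacent to $b$, that falls under one of the following cases.

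\textbf{Case 1.} $b'\in U\setminus Y_i$. By maximality of $Y_i$, some $y\in Y_i$ is not adjacent to $b'$. Then $y,b,b'$ is a chordless path, contrary to the convexity of $U$.

\textbf{Case 2.} $b'\in A_j\setminus U$ for some $j\neq i$. Since $Y_i\cup Y_j$ is not a clique, there are distinct non-adjacent $y\in Y_i$ and $y'\in Y_j$. A shortest path from $y$ to $y'$ inside $\{y,b,b',y'\}$ is chordless, has length at most $3$, and leaves $U$. This again contradicts convexity.

By the claim, $A_i\cap A_j=Y_i\cap Y_j$ for $i\neq j$, which gives (T1). The claim also shows that every clique in $T$ lies in some $A_i$, which gives (T2). Consequently, for each $\gamma\in\Gamma$, we have $T\cap\gamma A=A_i\cap\gamma A$ for some $i$. By \eqref{E:sub}, $T$ is a substructure.
\end{proof}

\section{Irreducible Substructures and the Hodkinson--Otto Theorem}\label{S:irreducible}

Part (ii) controls only small irreducible substructures. In a relational language this is enough, since irreducible structures are then cliques of the Gaifman graph. With functions, an irreducible structure may be large and sparse. To exclude large ones we use the sets $U_e$ a second time.

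\begin{lemma}\label{L:inject}
If $C$ is an irreducible substructure of $B$, then the projection $(x,K)\mapsto x$ is injective on $C$.
\end{lemma}

\begin{proof}
Suppose that $b=(x,K)$ and $b'=(x,K')$ are distinct points of $C$. By Lemma~\ref{L:otto}(b),
\[
G[\alpha_x]=\bigcap_{e\notin\alpha_x}G[E\setminus\{e\}].
\]
So there is $e\notin\alpha_x$ such that $K$ and $K'$ lie in different cosets of $G[E\setminus\{e\}]$. Let $Z$ be the one that contains $K$. Put
\begin{align*}
B_0&=\{(y,L)\in B : y\in U_e\},\\
B_1&=B_0\cup\{(y,L)\in B : L\subseteq Z\},\\
B_2&=B_0\cup\{(y,L)\in B : L\cap Z=\emptyset\}.
\end{align*}
If $(y,L)\in B\setminus B_0$, then $e\notin\alpha_y$, so $L$ lies in a single coset of $G[E\setminus\{e\}]$. Hence $B=B_1\cup B_2$.

Let $\gamma=hq\in\Gamma$. If $h\in Z$, then $\gamma A=B(h)$ is contained in $B_1$ and meets $B_2$ in $\gamma A\cap B_0$. If $h\notin Z$, the same holds with $B_1$ and $B_2$ exchanged. Now
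\[
\gamma A\cap B_0=\gamma(A\cap q^{-1}U_e),
\]
and $A\cap q^{-1}U_e\in\mathcal D$ by Lemma~\ref{L:count}(a). So $\gamma A\cap B_0$ is a substructure. By \eqref{E:sub}, $B_1$ and $B_2$ are substructures. Every active tuple lies in a translate, so $B$ is their free amalgam. Then $C$ is the free amalgam of $C\cap B_1$ and $C\cap B_2$. Both are proper, because $b'\notin B_1$ and $b\notin B_2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}(iii) and (iv)]
Let $C$ be an irreducible substructure of $B$. By Lemma~\ref{L:inject}, $|C|\leq|X|\leq n$. So $C$ lies in a tree of translates $A_0\cup\dots\cup A_r$. An irreducible substructure of a free amalgam lies in one of the two factors. By the observation after Definition~\ref{D:tree} and induction, $C$ lies in some $A_i$. This proves (iii).

For (iv), send $(x,K)\in B$ to $\theta(x)\in M$. This map is the identity on $A$. If $\gamma=hq\in\Gamma$, then it sends $\gamma a$ to $\theta(qa)$. By Lemma~\ref{L:count}(b), there is $\sigma\in\Aut(M)$ with $\theta(qa)=\sigma(a)$ for all $a\in A$. So the map is an embedding on each translate. By (i) and (iii), it is a homomorphism-embedding.
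\end{proof}

\section{Algebras, Steiner Systems and Graphs of Large Girth}\label{S:examples}

Let $2\leq t<k$. A \emph{partial Steiner $(t,k)$-system} is a set with a family of $k$-element subsets, called blocks, such that any $t$ points lie in at most one block. It is a \emph{Steiner system} if any $t$ points lie in exactly one block. Triple and quadruple systems are the cases $(t,k)=(2,3)$ and $(3,4)$. A subset is \emph{closed} if it contains every block that it meets in at least $t$ points. We encode a partial system by the $t$-ary function that sends $t$ distinct points of a block to that block, and all other tuples to $\emptyset$. The substructures are then the closed subsystems.

\begin{proof}[Proof of Corollary~\ref{C:examples}(a) and (b)]
Finite structures with partial functions form a free amalgamation class. So do finite partial Steiner $(t,k)$-systems: if blocks from the two factors of a free amalgam share $t$ points, both equal the value of the function at these points. Apply Theorem~\ref{T:classes}(iii).

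If $A$ has total functions, take a coherent EPPA-extension $B$ with partial functions, and replace each empty value $f(b_1,\dots,b_r)$ by $\{b_1\}$. (Nullary functions already have values in $A$.) This leaves $A$ a substructure and preserves all automorphisms.
\end{proof}

Cameron \cite{Ca} showed that a partial Steiner triple system can be completed so that its automorphisms extend. We need the extensions to respect composition, so we spell out a completion by switching in a binary geometry.

\begin{lemma}\label{L:complete}
Let $B$ be a finite partial Steiner triple or quadruple system. There is a finite Steiner system $B^*$ of the same kind whose points and blocks include those of $B$, and such that the action of $\Aut(B)$ on $B$ extends to an action on $B^*$ by automorphisms.
\end{lemma}

\begin{proof}
Regard $B$ as a basis of $\mathbb F_2^B$, on which $\Aut(B)$ acts linearly.

For triples, start with the system of non-zero vectors whose blocks are the triples with sum zero. For each block $\{a,b,c\}$ of $B$, replace
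\[
\{a,b,a+b\},\quad\{a,c,a+c\},\quad\{b,c,b+c\},\quad\{a+b,a+c,b+c\}
\]
by
\[
\{a,b,c\},\quad\{a,a+b,a+c\},\quad\{b,a+b,b+c\},\quad\{c,a+c,b+c\}.
\]
The two families cover the same twelve pairs. The six-point sets that arise from distinct blocks of $B$ share at most one vector, so the replacements do not interfere.

For quadruples, start with the system of vectors of odd weight whose blocks are the four-element sets with sum zero. Given a block $\{y_1,y_2,y_3,y_4\}$ of $B$, put $y_i'=y_i+\sum_jy_j$. Consider the sixteen transversals of the four pairs $\{y_i,y_i'\}$. The eight with an odd number of primed points are blocks. Replace them by the other eight. Both families cover each triple that meets three of the pairs exactly once. The eight-point sets that arise from distinct blocks of $B$ share at most two vectors, so again the replacements do not interfere.

Both constructions are invariant under $\Aut(B)$.
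\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:examples}(c)]
Given a finite triple or quadruple system $A$, take a coherent EPPA-extension $B$ from part (b), and pass to $B^*$. Since $A$ is a Steiner system whose blocks are blocks of $B^*$, it is closed in $B^*$. Compose $\phi$ with the homomorphism $\Aut(B)\to\Aut(B^*)$.
\end{proof}

Fix $g\geq3$. A set of vertices of a graph is \emph{closed} if it contains every path of length at most $g/2$ with both ends in it. Corollary~\ref{C:examples}(d) means the following. Every finite graph $A$ with no cycle of length at most $g$ is a closed induced subgraph of another such graph $B$, and the isomorphisms between closed induced subgraphs of $A$ extend coherently to automorphisms of $B$.

\begin{proof}[Proof of Corollary~\ref{C:examples}(d)]
Closed sets are stable under intersections, and a subset of a closed set $D$ is closed in $A$ if and only if it is closed in $D$. So the isomorphisms in question form an inverse monoid $P$. Apply Theorem~\ref{T:main} in the language of graphs with $n=|A|+g$. The resulting $B$ is a graph, since its edges lie in translates.

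Let $A_0\cup\dots\cup A_r$ be a tree of translates, and put $T_i=A_0\cup\dots\cup A_i$. We show by induction that $T_i$ has no cycle of length at most $g$ and that $A_0,\dots,A_i$ are closed in $T_i$. The graph $T_i$ is the free amalgam of $T_{i-1}$ and $A_i$ over a set $D=A_i\cap A_j$ with $j<i$. By Theorem~\ref{T:main}(i), $D$ is closed in $A_i$ and in $A_j$, and hence in $T_{i-1}$. Consider a path with both ends in $D$ whose interior is non-empty and avoids $D$. It lies in one factor, so its length exceeds $g/2$. It follows that both factors are closed in $T_i$. Moreover, a cycle that lies in neither factor contains two edge-disjoint paths of this kind, so its length exceeds $g$. This completes the induction.

A cycle of length at most $g$ in $B$ would lie in a tree of translates, so there is none. Finally, $A$ together with any path of length at most $g/2$ lies in a tree of translates. By (T2), $A$ is one of its members $A_i$. Hence $A$ is closed in $B$.
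\end{proof}

Part (c) relies on the completions of Lemma~\ref{L:complete}, which we have only for triples and quadruples. We leave the other cases open.

\smallskip
\noindent\textbf{Question.} Does the class of finite Steiner $(t,k)$-systems have EPPA for all $2\leq t<k$?

\section{Automorphism Groups of the Fra\"{\i}ss\'e Limits}\label{S:groups}

Let $\mathcal C$ be one of the classes in Corollary~\ref{C:groups}. Here an algebra is a structure with total functions and no relations, and we include the empty structure in $\mathcal C$. By the results above, $\mathcal C$ has coherent EPPA. It also has the following property.
\begin{itemize}[leftmargin=2.5em]
\item[$(*)$] If $B_1,B_2\in\mathcal C$ intersect in a common substructure $A$, then both are substructures of some $C\in\mathcal C$ such that any $g_1\in\Aut(B_1)$ and $g_2\in\Aut(B_2)$ that preserve $A$ and agree on it have a common extension in $\Aut(C)$.
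\end{itemize}
Indeed, $g_1\cup g_2$ is an automorphism of the free amalgam of $B_1$ and $B_2$. For algebras and Steiner systems, we complete this amalgam as in Section~\ref{S:examples}.

Thus $\mathcal C$ has a Fra\"{\i}ss\'e limit $M$. This is the union of a countable chain of members of $\mathcal C$, every member of $\mathcal C$ embeds in it, and every isomorphism between its finite substructures extends to an automorphism. We give $\Aut(M)$ the topology of pointwise convergence. The two subsections below prove Corollary~\ref{C:groups}, following the arguments used for relational structures in \cite[Section 5]{SS}.

\subsection{A dense locally finite subgroup}

Enumerate $M$. Choose finite substructures $A_0\subseteq A_1\subseteq\cdots$ of $M$ such that $A_{i+1}$ is a coherent EPPA-extension of a finite substructure containing $A_i$ and the $i$-th point. Coherence gives a homomorphism $\Aut(A_i)\to\Aut(A_{i+1})$ that extends each automorphism. The direct limit of these groups is a locally finite subgroup of $\Aut(M)$. It is dense, because every element of $\Part(A_i)$ extends to an element of $\Aut(A_{i+1})$.

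\subsection{Ample generics}

A Polish group has \emph{ample generics} if, for each $r\geq1$, its action by diagonal conjugation on $r$-tuples of its elements has a comeagre orbit. An \emph{$r$-system} is a member of $\mathcal C$ together with $r$ partial automorphisms. By a theorem of Kechris and Rosendal \cite[Theorem 6.2]{KR}, $\Aut(M)$ has ample generics if, for each $r$, the $r$-systems have the joint embedding property and every $r$-system extends to one over which $r$-systems can be amalgamated. (Their theorem is stated for ordinary first-order structures. It applies here after $M$ is replaced by the relational structure that names all orbits on tuples. This does not change the group, and each system for that structure extends to a system in our sense.)

Call a system \emph{full} if its $r$ maps are automorphisms. By EPPA, every system extends to a full one. Given two extensions of a full system, extend both to full systems and amalgamate them by $(*)$. Amalgamating over the empty system gives joint embedding. So $\Aut(M)$ has ample generics. By \cite[Theorem 1.6]{KR}, it then has the small index property: every subgroup of index less than $2^{\aleph_0}$ is open.

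\end{document}
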